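\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}

\title{Uniformly bounded eigenfunctions on flat two-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Schr\"odinger operator on a flat two-torus has eigenvalues of bounded multiplicity and uniformly bounded normalized eigenfunctions whenever its potential is a nonconstant real trigonometric polynomial. No genericity condition is needed, the lattice is arbitrary, and the bounds are uniform in the quasimomentum. Analytic potentials behave differently: on the square torus a generic one has simple spectrum and unbounded eigenfunctions, a possibility raised by Toth and Zelditch.
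\end{abstract}

\subjclass[2020]{Primary 35P20; Secondary 11P21, 35J10}

\maketitle

\section{Introduction}

A {\bf potential} on the flat torus $\TT=\RR^2/\Gamma$ is a continuous real function $V$. We write its Fourier series as $\sum_{\theta\in\Lambda}v_\theta e^{i\theta\cdot x}$, where $\Lambda=\{\theta:\theta\cdot\Gamma\subseteq2\pi\ZZ\}$, and give $\TT$ total measure $1$. For $\kappa\in\RR^2$, let $\lambda_1(\kappa)\le\lambda_2(\kappa)\le\cdots$ be the eigenvalues, repeated according to multiplicity, of
$$H_\kappa=(-i\nabla+\kappa)^2+V .$$
Thus $H_0=-\Delta+V$. Let $m(V,\kappa)$ be the supremum of the multiplicities, and put
$$M(V,\kappa)=\sup\{\|u\|_\infty/\|u\|_2 : u\text{ an eigenfunction of }H_\kappa\}.$$
Testing on the reproducing kernel of an eigenspace gives $m\le M^2$.

For which potentials are these quantities finite? On the square torus $\RR^2/(2\pi\ZZ)^2$ we have $m(0,0)=\infty$, because an integer can be a sum of two squares in arbitrarily many ways. A nonconstant potential should split the multiple eigenvalues, but at high energy the splitting is very small. Toth and Zelditch \cite[\S4.4]{TZ02} asked what then becomes of the large sup norms. They may be destroyed, or they may survive even though every eigenvalue has become simple.

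Asymptotic expansions of the eigenvalues are well developed (see Feldman, Kn\"orrer and Trubowitz \cite{FKT90}, Friedlander \cite{Fr90}, Bambusi, Langella and Montalto \cite{BLM}), but they do not say how many eigenvalues can coincide. The closest result is due to Wang \cite{Wa11}. On the square torus, for trigonometric polynomials satisfying a genericity condition, she proved that $H_0$ has bounded multiplicities and that the Fourier series of its eigenfunctions are exponentially localized about boundedly many frequencies. Hence $M(V,0)<\infty$ for these potentials. She also bounded the multiplicities for separable potentials.

In this paper we settle the case of all nonconstant trigonometric polynomials, on all flat two-tori. The underlying localization statement is Theorem \ref{main}. Here is its principal consequence.

\begin{thm}\label{introbounded}
Let $V$ be a nonconstant real trigonometric polynomial on any flat two-torus. There is an integer $C$ such that, for all $\kappa\in\RR^2$, all $j\ge1$ and all eigenfunctions $u$ of $H_\kappa$,
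$$\lambda_{j+C}(\kappa)-\lambda_j(\kappa)\ge(2+|\lambda_j(\kappa)|)^{-C}
\qquad\text{and}\qquad \|u\|_\infty\le C\|u\|_2 .$$
In particular, $m(V,\kappa)\le C$ and $M(V,\kappa)\le C$.
\end{thm}

\begin{example}
Let $\theta_1,\theta_2,\theta_3$ be unit vectors with sum zero, and let $c$ be a nonzero real number. The honeycomb potential $c\sum_j\cos(\theta_j\cdot x)$ has uniformly bounded normalized Bloch waves, and the number of its band functions that meet at one point is bounded.
\end{example}

The hypothesis on $V$ cannot be weakened to analyticity. For $\rho>0$, let $\mathcal A_\rho$ be the Banach space of potentials on the square torus with $\|V\|_\rho=\sum|v_\theta|e^{\rho|\theta|}<\infty$.

\begin{thm}\label{introgeneric}
For every $V$ in a residual subset of $\mathcal A_\rho$, all eigenvalues of $-\Delta+V$ are simple and $M(V,0)=\infty$.
\end{thm}

So the second possibility of Toth and Zelditch does occur, and is even the typical one. To our knowledge, this had not been shown before.

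Theorem \ref{introbounded} reduces to counting the points of $\kappa+\Lambda$ that lie very close to the curve defined by the perturbation series at energy $R^2$. On the square torus with $\kappa=0$, these points lie exactly on one circle. In general they are only near a circle, and we use the determinant method of Bombieri and Pila \cite{BP89} to place them on an algebraic curve of bounded degree (Proposition \ref{curve}). For earlier uses of that method on points near a curve, see Huxley \cite{Hu07} and Heath-Brown \cite{HB09}.

We then have to intersect the algebraic curve with the one given by the perturbation series. In place of a genericity condition, we prove that the latter is always transcendental (Proposition \ref{transcendence}). This comes down to a statement about Hill's equation for one of the directional potentials of Eskin, Ralston and Trubowitz \cite{ERT84}, which we obtain from the Poisson representation of the Lyapunov exponent used by Marchenko and Ostrovskii \cite{MO75}. We do not compute the constant $C$.

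\section{Counting irregular sites}\label{Scounting}

Throughout this section $V$ is a nonconstant real trigonometric polynomial. Subtracting its mean only shifts the spectrum, so we assume $v_0=0$. Let $S=\{\theta:v_\theta\ne0\}$, so that $S=-S$. Let $S_k$ be the set of nonzero vectors that are sums of at most $k$ elements of $S$.

A {\bf site} is a point of $\kappa+\Lambda$. If $u=\sum_\xi a(\xi)e^{i(\xi-\kappa)\cdot x}$, the equation $H_\kappa u=\lambda'u$ says that at every site $\xi$,
\begin{equation}\label{eq}
(|\xi|^2-\lambda')a(\xi)+\sum_{\theta\in S}v_\theta\, a(\xi-\theta)=0 .
\end{equation}

Fix an integer $K\ge3$, to be chosen in Proposition \ref{count}. We take $R$ large in terms of $V$, $\Gamma$ and $K$. Implied constants may depend on these three data, but never on $\kappa$ or $R$. For a site $\xi$ we put $q=|\xi|^2-R^2$, and for a bounded function $a$ on the sites we put
$$a^*(\xi)=\sup_{\xi'}e^{-|\xi-\xi'|}|a(\xi')| .$$

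\begin{defn}\label{irregular}
A site $\xi$ is {\bf irregular} if $|a(\xi)|>\frac12a^*(\xi)$ for some bounded solution $a$ of (\ref{eq}) with $|\lambda'-R^2|\le R^{-K}$. It is {\bf resonant} if $|\xi\cdot\theta|\le R^{1/4}$ for some $\theta\in S_K$.
\end{defn}

If $\xi$ is irregular, the corresponding solution satisfies $a(\xi)\neq0$ and
\begin{equation}\label{neighbours}
|a(\xi+\theta)|\le2e^{|\theta|}|a(\xi)|\qquad(\theta\in\Lambda).
\end{equation}
By (\ref{eq}), it follows that $q=O(1)$. Our aim is to show that there are $O(1)$ irregular sites.

\begin{lemm}\label{resonant}
There are $O(1)$ resonant irregular sites.
\end{lemm}

\begin{proof}
Fix $\theta\in S_K$ and take orthonormal coordinates $(\tau,\eta)$ with $\theta$ on the $\tau$-axis. Since $\theta\in\Lambda$, the values of $\eta$ on the sites form an arithmetic progression. If $\tau=O(R^{1/4})$ and $q=O(1)$, then $\eta=\pm R+o(1)$, which leaves at most two values of $\eta$. For each of them, $\tau$ lies in an arithmetic progression of fixed step and $\tau^2$ lies in an interval of bounded length.
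\end{proof}

At the other irregular sites we use the usual perturbation series. For indeterminates $y_\theta$, put
$$\Phi_k(y)=\sum_{n=1}^k(-1)^{n-1}\sum_{\theta_1,\dots,\theta_n\ne0}
v_{-\theta_1}v_{\theta_1-\theta_2}\cdots v_{\theta_{n-1}-\theta_n}v_{\theta_n}\,y_{\theta_1}\cdots y_{\theta_n}.$$
This is a polynomial in the $y_\theta$ with $\theta\in S_k$. Also put
\begin{equation}\label{g}
g(\xi)=-\frac14\sum_{\theta\in S}\frac{|v_\theta|^2|\theta|^2}{(\xi\cdot\theta)^2}.
\end{equation}

\begin{lemm}\label{expansion}
Let $\xi$ be a nonresonant irregular site. Let $y_\theta=(q+2\xi\cdot\theta+|\theta|^2)^{-1}$ and $\mu_k=\max_{\theta\in S_k}|\xi\cdot\theta|^{-1}$. Then
$$q=\Phi_k(y)+O(\mu_k^k)\quad(1\le k\le K),\qquad q=g(\xi)+O(\mu_3^3)=O(\mu_3^2).$$
\end{lemm}

\begin{proof}
Take $a$ and $\lambda'$ as in Definition \ref{irregular}. For $\theta\in S_k$ we have $\bigl||\xi+\theta|^2-\lambda'\bigr|\ge|\xi\cdot\theta|$. Start from (\ref{eq}) at $\xi$, and replace each $a(\xi+\theta)$ with $\theta\ne0$ by the value that (\ref{eq}) gives for it. After $k$ rounds, the terms in $a(\xi)$ add up to $\Phi_k$, and the others are $O(\mu_k^k|a(\xi)|)$ by (\ref{neighbours}). Replacing $\lambda'$ by $R^2$ costs $O(R^{-K})=O(\mu_k^k)$. This proves the first formula.

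Now take $k=3$. Pairing $\theta$ with $-\theta$, the part of $\Phi_3$ with $n=1$ is
$$\sum_{\theta\in S}\frac{|v_\theta|^2(q+|\theta|^2)}{(q+|\theta|^2)^2-4(\xi\cdot\theta)^2}.$$
Hence $q=O(\mu_3^2)$, and then this part equals $g(\xi)+O(\mu_3^4)$. The part with $n=2$ is
$$\sum_{\substack{\alpha,\beta,\delta\in S\\ \alpha+\beta+\delta=0}}\frac{v_\alpha v_\beta v_\delta}{4(\xi\cdot\alpha)(\xi\cdot\delta)}+O(\mu_3^3).$$
The sum vanishes, as one sees by averaging over cyclic permutations of $(\alpha,\beta,\delta)$. The part with $n=3$ is $O(\mu_3^3)$.
\end{proof}

We use the determinant method of \cite{BP89} in the following form.

\begin{lemm}\label{det}
Let $D\ge1$ and $n=(D+1)(D+2)/2$. Let $p_1,\dots,p_n$ be real polynomials in two variables, of degree at most $D$, whose coefficient matrix has determinant at least $c>0$ in absolute value. Let $\psi$ be an affine map of $\RR^2$ with Jacobian $\pm1/J$, where $J>0$. Let $Z$ be a set of sites on which $|p_i\circ\psi|\le\epsilon_i$ for each $i$. If
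$$n!\,J^{nD/3}\epsilon_1\cdots\epsilon_n<c\,\operatorname{covol}(\Lambda)^{nD/3},$$
then $Z$ lies on an algebraic curve of degree at most $D$.
\end{lemm}

\begin{proof}
Consider $\det(z_k^\alpha)$, where $z_1,\dots,z_n\in\RR^2$ and $|\alpha|\le D$. Applying an affine map to the $z_k$ multiplies this determinant by the Jacobian to the power $\sum_{j\le D}j(j+1)/2=nD/3$. For $z_k\in\psi(Z)$, it is therefore an integer multiple of $(\operatorname{covol}(\Lambda)/J)^{nD/3}$. It is also at most $c^{-1}|\det(p_i(z_k))|\le c^{-1}n!\,\epsilon_1\cdots\epsilon_n$ in absolute value. So it always vanishes, and the monomials of degree at most $D$ are linearly dependent on $\psi(Z)$.
\end{proof}

\begin{prop}\label{curve}
There is an integer $D$, independent of $K$, such that for all large $R$ and all $\kappa$ the nonresonant irregular sites lie on an algebraic curve of degree at most $D$.
\end{prop}

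\begin{proof}
Let $b=\#S\ge2$ and $\varepsilon=1/(4b)$. We divide the sites into classes, whose number depends only on $V$, and find a curve for each class. In each case the degree is fixed first, in terms of $V$, and $R$ is then taken large.

\emph{The sites with $|\xi\cdot\theta|\ge R^{1-\varepsilon}$ for all $\theta\in S_3$.} Put $z=\psi(\xi)=\xi/R$, so that $J=R^2$. Define
$$Q=|z|^2-1,\qquad B=\prod_{\theta\in S}(z\cdot\theta),\qquad F=BQ-R^{-4}Bg(z).$$
As $S=-S$, the product $Bg$ is a polynomial of degree $b-2$. At our sites $Q=q/R^2$ and $F=B(z)(q-g(\xi))/R^2$, so Lemma \ref{expansion} gives
$$Q=O(R^{-4+2\varepsilon}),\qquad F=O(R^{-5+3\varepsilon}).$$

The forms $|z|^2$ and $B$ are coprime. Hence $\RR[z_1,z_2]$ is a free module over $\RR[|z|^2,B]$, with a finite homogeneous basis $(h_k)$. The products $h_kQ^iB^j$ with $\deg h_k+2i+bj\le D$ then form a basis of the polynomials of degree at most $D$. We apply Lemma \ref{det} to the polynomials
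$$h_kQ^{i-l}B^{j-l}F^{l},\qquad l=\min(i,j).$$
They tend to this basis as $R\to\infty$, so we may take $c\gg1$. Their values at our sites are $O(R^{-(4-2\varepsilon)i-(1-\varepsilon)l})$.

As $D\to\infty$, the pairs $(s_1,s_2)=(2i/D,bj/D)$ equidistribute in the triangle $s_1,s_2\ge0$, $s_1+s_2\le1$. On this triangle $s_1$ has mean $1/3$ and $\min(s_1,s_2)$ has mean $1/6$. So $i/D$ has mean $1/6+o(1)$, and $l/D$ has mean at least $1/(6b)+o(1)$. The exponent of $R$ in $J^{nD/3}\epsilon_1\cdots\epsilon_n$, divided by $nD$, is thus at most
$$\frac23-\frac{4-2\varepsilon}6-\frac{1-\varepsilon}{6b}+o(1)=\frac1{12b}-\frac{1-\varepsilon}{6b}+o(1).$$
This is negative for large $D$, and Lemma \ref{det} applies.

\emph{The remaining sites.} Each of these satisfies
$$TR^{-\varepsilon/2}<|\xi\cdot\theta|\le T,\qquad T=R^{\alpha},$$
for some $\theta\in S_3$ and one of the finitely many numbers $\alpha=1-\varepsilon-j\varepsilon/2>1/4$, where $j\ge0$ is an integer. Fix $\theta$ and $\alpha$, and take coordinates $(\tau,\eta)$ as in Lemma \ref{resonant}. The two signs of $\eta$ are treated alike, so assume $\eta>0$. If $\theta'\in S_3$ is not parallel to $\theta$, then $|\xi\cdot\theta'|\gg R$. Hence $\mu_3\ll R^{\varepsilon/2}/T$ and $q=O(R^{\varepsilon}/T^2)$.

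Put $\psi(\xi)=(X,Y)=(\tau/T,(\eta-R)R/T^2)$, so that $J=R^{3\alpha-1}$. At our sites $X$ and $Y$ are bounded, and
$$Q:=X^2+2Y+(T/R)^2Y^2=q/T^2=O(R^{\varepsilon-4\alpha}).$$
We use the polynomials $X^kY^jQ^i$ with $k\in\{0,1\}$ and $k+j+2i\le D$. When they are ordered by degree in $X$, their coefficient matrix is unitriangular. Again $i/D$ has mean $1/6+o(1)$, so the exponent of $R$, divided by $nD$, is
$$\frac{3\alpha-1}3+\frac{\varepsilon-4\alpha}6+o(1)=\frac{2\alpha-2+\varepsilon}6+o(1)\le-\frac\varepsilon6+o(1).$$
Lemma \ref{det} applies for large $D$. The union of all the curves found is the required one.
\end{proof}

\begin{remark}\label{margin}
In the first case, the powers of $Q$ alone would not suffice: even with $\varepsilon=0$, their gain $4/6$ only equals the cost $2/3$. The whole margin comes from the rational function $g$.
\end{remark}

We next parametrize the curve defined by the perturbation series. For $w\in\CC^*$ put
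\begin{equation}\label{variables}
\zeta(w)=R\Bigl(\frac{w+w^{-1}}2,\frac{w-w^{-1}}{2i}\Bigr),\qquad
x_\theta=\frac1{2\zeta(w)\cdot\theta},\qquad t=R^{-2}.
\end{equation}
Each $\zeta(w)\cdot\theta$ has two simple zeros, both on the unit circle. Let $Z_K$ be the set of these zeros for $\theta\in S_K$. An irregular site can be written uniquely as $\xi=\zeta(w)\sqrt{1+tq}$ with $|w|=1$, and we call $w$ its {\bf parameter}. The numbers $y_\theta$ of Lemma \ref{expansion} are then
\begin{equation}\label{y}
y_\theta=\frac{x_\theta}{\sqrt{1+tq}+(q+|\theta|^2)x_\theta}.
\end{equation}

Regard $q$, $t$ and the $x_\theta$ as independent variables, with $y$ given by (\ref{y}). Since $\Phi_K(y)$ vanishes for $x=0$, the equation $q=\Phi_K(y)$ has a unique holomorphic solution $q_K(x,t)$ near the origin. Increasing $K$ changes only the terms of degree greater than $K$. So the $q_K$ converge to a formal series $q_\infty$, which has finitely many terms of each degree. Let $U=\sqrt{1+tq_\infty}$, and let $U_K$ be its part of total degree at most $K$. Substituting (\ref{variables}), with $R$ as an indeterminate, we obtain
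$$\gamma=\zeta U\in\CC(w)((R^{-1}))^2,\qquad \gamma_K=\zeta U_K .$$
The coordinates of $\gamma_K$ are Laurent polynomials in $R$, whose coefficients have poles only in $Z_K\cup\{0,\infty\}$. The series $\gamma-\gamma_K$ has degree at most $-K$ in $R$.

\begin{lemm}\label{approx}
A nonresonant irregular site $\xi$ with parameter $w$ satisfies
$$\operatorname{dist}(w,Z_K)\gg R^{-3/4},\qquad \xi=\gamma_K(w)+O(R^{1-K/4}).$$
\end{lemm}

\begin{proof}
The first estimate is the nonresonance condition. It gives $x_\theta=O(R^{-1/4})$ for $\theta\in S_K$. By Lemma \ref{expansion}, $q=o(1)$ and $q-\Phi_K(y)=O(R^{-K/4})$. The derivative of $q-\Phi_K(y)$ with respect to $q$ is $1+o(1)$ near $0$, so $q=q_K(x,t)+O(R^{-K/4})$. Finally, $U_K$ is the Taylor polynomial of degree $K$ of $\sqrt{1+tq_K}$.
\end{proof}

To show that $\gamma$ is transcendental we need a fact in one dimension. Let $W=\sum v_\theta e^{i\theta x}$, with $\theta\in(2\pi/L)\ZZ$, be a nonconstant real trigonometric polynomial of mean zero. Let $\Phi^0$ be the series defined for $W$ like $\Phi_k$, but with $n$ running to infinity. Let $q^0(\sigma)\in\sigma^{-1}\CC[[\sigma^{-1}]]$ be the formal solution of
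\begin{equation}\label{hilleq}
q=\Phi^0(y),\qquad y_\theta=(q+2\sigma\theta+\theta^2)^{-1}.
\end{equation}

\begin{lemm}\label{hill}
The series $q^0$ is transcendental over $\CC(\sigma)$.
\end{lemm}

\begin{proof}
We use the following facts about $-\psi''+W\psi=E\psi$ (see Magnus and Winkler \cite{MW66}). The discriminant $\mathfrak D(E)$ is entire, and the Floquet multipliers are $e^{\pm LY}$, where $2\cosh(LY)=\mathfrak D(E)$. Let $E_0$ be the lowest periodic eigenvalue. Then $\mathfrak D^{-1}([-2,2])\subseteq[E_0,\infty)$, the function $\mathfrak D-2$ has a simple zero at $E_0$, and $\mathfrak D>2$ on $(-\infty,E_0)$. So the Lyapunov exponent $\chi(E)=|\operatorname{Re}Y|$ is continuous on $\CC$, and is positive and harmonic off $[E_0,\infty)$. The constant function has Rayleigh quotient $0$ and is not an eigenfunction, so $E_0<0$.

We first relate $\chi$ to $q^0$. Take $\sigma=i\omega$ with $\omega>0$ large, and $|q|\le1$. Then $y_\theta=O(1/\omega)$ uniformly in $\theta\neq0$. So $\Phi^0$ converges geometrically and is $O(1/\omega)$. It is real for real $q$, since negating all the $\theta_j$ conjugates each term. By Rouch\'e's theorem, (\ref{hilleq}) has a unique solution $q(\omega)$ in the unit disc. It is real and continuous in $\omega$, and truncating $\Phi^0$ shows that its asymptotic expansion is $q^0(i\omega)$. The substitutions of Lemma \ref{expansion}, continued indefinitely, also converge. They give the Fourier coefficients of a periodic function $p$ of mean $1$ such that $e^{-\omega x}p(x)$ solves the differential equation with $E=-\omega^2-q(\omega)$. Therefore
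\begin{equation}\label{lyap}
\chi(-\omega^2-q(\omega))=\omega .
\end{equation}
The involution $(\theta_1,\dots,\theta_n)\mapsto(-\theta_n,\dots,-\theta_1)$ preserves the coefficients in $\Phi^0$, so $q^0$ is even. Inverting (\ref{lyap}), we get an asymptotic expansion
\begin{equation}\label{inverse}
\chi(E_0-r^2)\sim r+\sum_{j\ge0}c_jr^{-2j-1}\qquad(r\to+\infty).
\end{equation}

Suppose that $q^0$ is algebraic. Then the series in (\ref{inverse}) is algebraic too, and hence converges for large $r$. The function $z\mapsto\chi(E_0+z^2)$ is positive and harmonic in the upper half-plane. Its Poisson representation, together with (\ref{inverse}), gives a nonnegative measure $\nu$ on $\RR$ such that
$$\chi(E_0-r^2)=r+r\int\frac{d\nu(s)}{s^2+r^2}.$$
By induction on $j$ and monotone convergence,
$$\int s^{2j}\,d\nu(s)=\lim_{r\to\infty}\int\frac{s^{2j}r^2}{s^2+r^2}\,d\nu(s)=(-1)^jc_j .$$
These moments grow at most geometrically, so $\nu$ has compact support. It follows that (\ref{inverse}) is an equality for large $r$. Thus $\chi$ agrees on $(-\infty,E_0)$ with an algebraic function $Y(E)$.

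Every branch of $Y$ satisfies $2\cosh(LY)=\mathfrak D$. Continuation along a loop therefore sends $Y$ to $\pm Y+2\pi ik/L$ for some integer $k$, and a loop around $E_0$ sends $Y$ to $-Y$. If some loop had $k\ne0$, we could obtain a loop acting as a nonzero translation, and $Y$ would have infinitely many branches. So $Y^2$ is single-valued, and hence rational. It has no finite pole, since $\cosh(LY)$ would be unbounded near one. By (\ref{lyap}), $Y^2=-E+o(1)$ as $E\to-\infty$, so $Y^2=-E$. But $Y(E_0)=0$ and $E_0<0$, a contradiction.
\end{proof}

\begin{prop}\label{transcendence}
The two coordinates of $\gamma$ are algebraically independent over $\CC((R^{-1}))$.
\end{prop}

\begin{proof}
Choose orthonormal coordinates whose first axis contains an element of $S$, and write $\gamma=(\tau,\eta)$. The terms of $V$ with frequency on this axis form a potential $W$ as in Lemma \ref{hill}. Near the point $w$ at which $\zeta=(0,R)$, there is a local coordinate $s$ such that $\zeta=R(s,\sqrt{1-s^2})$. Put $\sigma=Rs$. Expansion in $s$ embeds $\CC(w)((R^{-1}))$ in $\CC((s))((\sigma^{-1}))$. We work in the subring
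$$\mathcal R=\CC[[s]]((\sigma^{-1})),$$
on which setting $s=0$ is a homomorphism to $\CC((\sigma^{-1}))$.

Since $R^{-1}=s/\sigma$, the ring $\mathcal R$ contains $\CC[[R^{-1}]]$, and setting $s=0$ sends such a series to its constant term. In particular it sends $t$ to $0$. If $\theta=(\theta',0)$, then $x_\theta=1/(2\sigma\theta')$. If $\theta=(\theta',\theta'')$ with $\theta''\ne0$, then
$$x_\theta=\frac{s}{2\sigma(s\theta'+\sqrt{1-s^2}\,\theta'')}\in\frac s\sigma\,\CC[[s]].$$
So $q_\infty\in\mathcal R$. Setting $s=0$ removes from the series $\Phi_k$ every term in which some $\theta_j$ is off the axis, and turns (\ref{y}) into the formula in (\ref{hilleq}). It therefore sends $q_\infty$ to $q^0$. The elements
$$\tau=\sigma U,\qquad E:=R^2-\eta^2=\tau^2-q_\infty$$
also lie in $\mathcal R$, and are sent to $\sigma$ and $\sigma^2-q^0$.

If $\tau$ and $\eta$ were algebraically dependent over $\CC((R^{-1}))$, so would be $\tau$ and $E$. Multiply a relation between the latter by a power of $R$, so that its coefficients lie in $\CC[[R^{-1}]]$ and one of them has nonzero constant term. Setting $s=0$ gives a nontrivial relation over $\CC$ between $\sigma$ and $\sigma^2-q^0$. This contradicts Lemma \ref{hill}.
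\end{proof}

From now on $D$ is the integer of Proposition \ref{curve}, and $n=(D+1)(D+2)/2$.

\begin{lemm}\label{basis}
There are polynomials $P_1,\dots,P_n$ in two variables, of degree at most $D$ and with coefficients in $\CC[R,R^{-1}]$, such that
$$P_j(\gamma)\in\varphi_j+R^{-1}\CC(w)[[R^{-1}]],$$
where $\varphi_1,\dots,\varphi_n\in\CC(w)$ are linearly independent over $\CC$.
\end{lemm}

\begin{proof}
Consider the $n$-dimensional space of polynomials of degree at most $D$ over the complete field $\CC((R^{-1}))$. By Proposition \ref{transcendence}, $P\mapsto\exp(\deg_RP(\gamma))$ is a norm on it. All norms on this space are equivalent, so the unit ball is a free $\CC[[R^{-1}]]$-module of rank $n$. Let $(P_j)$ be a basis of this module, and let $\varphi_j$ be the constant term of $P_j(\gamma)$. If $\sum c_j\varphi_j=0$ with $c_j\in\CC$, then $R\sum c_jP_j$ is in the unit ball, which forces all $c_j$ to vanish. Truncating the coefficients of the $P_j$ at a high enough order does not change the $\varphi_j$.
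\end{proof}

\begin{prop}\label{count}
If $K$ is large enough in terms of $V$ and $\Gamma$, there are $O(1)$ irregular sites.
\end{prop}

\begin{proof}
Choose an integer $A\ge D$ such that the coefficients of the $P_j$ have degree at most $A-D$ in $R$. Let $N$ be an integer bounding the degrees of all nonzero linear combinations of the rational functions $\varphi_j$. Neither $A$ nor $N$ depends on $K$. We take $K>68(A+N)$.

The $P_j$ are linearly independent over $\CC((R^{-1}))$, because the $\varphi_j$ are so over $\CC$. For large numerical $R$ they thus form a basis of the polynomials of degree at most $D$. Write an equation of the curve in Proposition \ref{curve} as $P=\sum c_jP_j$ with $\max|c_j|=1$, and put
$$f(w)=P(\gamma_K(w)).$$
This is a rational function of degree $O(1)$, with poles only in $Z_K\cup\{0,\infty\}$. It has three properties.
\begin{enumerate}
\item[(a)] On compact subsets of $\CC^*\setminus Z_K$ we have $f=\sum c_j\varphi_j+O(1/R)$. Indeed, $P_j(\gamma)-P_j(\gamma_K)$ has degree at most $A-1-K<0$ in $R$. In particular, $f\ne0$.
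\item[(b)] If $\frac12\le|w|\le2$ and $\operatorname{dist}(w,Z_K)\ge R^{-7/8}$, then $f(w)=O(R^A)$. Indeed, $x_\theta=O(R^{-1/8})$ there, so $\gamma_K=O(R)$.
\item[(c)] At the parameter of a nonresonant irregular site, $f=O(R^{A-K/4})$. This follows from Lemma \ref{approx}, since $P$ vanishes at the site.
\end{enumerate}

We claim that, for large $R$, the parameter of every nonresonant irregular site is within $1/R$ of a zero of $f$. Irregular sites whose parameters differ by $O(1/R)$ are at bounded distance from one another, and $f$ has $O(1)$ zeros. So the claim and Lemma \ref{resonant} prove the proposition.

Suppose the claim fails along a sequence $R\to\infty$, for parameters $w_R$. We may assume that $w_R\to p$ and that the $c_j$ converge, so that $\sum c_j\varphi_j\to\varphi\neq0$. Take a small closed disc centred at $p$ that contains no zero of $\varphi$ and no point of $Z_K$, except possibly $p$. Let $z_1,\dots,z_s$ be the zeros of $f$ in this disc, with multiplicity, and let $k\ge0$ be the order of its pole at $p$. Both $s$ and $k$ are bounded. By (a) and the argument principle, the $z_i$ tend to $p$ and $s-k=\operatorname{ord}_p\varphi\le N$. The function $f(w)(w-p)^k/\prod(w-z_i)$ has no zeros or poles in the disc. Its modulus is $\asymp1$ on the boundary, and therefore inside. Hence, on the disc,
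\begin{equation}\label{factor}
|f(w)|\asymp|w-p|^{s-k}\prod_{i=1}^s\Bigl|\frac{w-z_i}{w-p}\Bigr| .
\end{equation}

If $p\notin Z_K$, then $k=0$ and $s\le N$. This gives $|f(w_R)|\gg R^{-N}$, contrary to (c).

If $p\in Z_K$, call $z_i$ \emph{far} when $|z_i-p|\ge R^{-13/16}$, and let $s'$ be the number of far zeros. On the circle $|w-p|=R^{-7/8}$ there is a point at distance $\gg R^{-7/8}$ from every $z_i$. At that point (b) and (\ref{factor}) give $R^A\gg R^{-N+s'/16}$. So $s'\le16(A+N)$ for large $R$, a bound independent of $K$.

Now evaluate (\ref{factor}) at $w_R$. Since $|w_R-p|\gg R^{-3/4}$, a zero that is not far contributes a factor at least $1/2$. A far zero contributes at least $1/R$, by the choice of $w_R$. Thus
$$|f(w_R)|\gg R^{-N-16(A+N)} .$$
This contradicts (c), because $K/4>17(A+N)$.
\end{proof}

\begin{thm}\label{main}
Let $V$ be a nonconstant real trigonometric polynomial on a flat two-torus. There is an integer $C$ with the following property. For all $\kappa\in\RR^2$ and $\lambda\in\RR$, there is a set $\Sigma$ of at most $C$ sites such that every eigenfunction $\sum a(\xi)e^{i(\xi-\kappa)\cdot x}$ of $H_\kappa$ with eigenvalue within $(2+|\lambda|)^{-C}$ of $\lambda$ satisfies
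$$|a(\xi)|\le\max_{\xi'\in\Sigma}e^{-|\xi-\xi'|}|a(\xi')|\qquad\text{at every site }\xi .$$
\end{thm}

\begin{proof}
The normalization $v_0=0$ affects only the value of $C$. Fix $K$ as in Proposition \ref{count}, and take $C\ge K$. If $\lambda=R^2$ is large, let $\Sigma$ be the set of irregular sites. Otherwise define $\Sigma$ in the same way, but with the condition $|\lambda'-\lambda|\le1$. In that case $\Sigma$ lies in a fixed disc, by (\ref{eq}) and (\ref{neighbours}). In both cases $\#\Sigma=O(1)$.

For $\xi'\notin\Sigma$, the triangle inequality gives
$$e^{-|\xi-\xi'|}|a(\xi')|\le\tfrac12e^{-|\xi-\xi'|}a^*(\xi')\le\tfrac12a^*(\xi).$$
As $0<a^*(\xi)<\infty$, the supremum defining $a^*(\xi)$ is attained on $\Sigma$. It remains to note that $|a(\xi)|\le a^*(\xi)$.
\end{proof}

\section{Some applications}

We now deduce Theorem \ref{introbounded}, and then use the function $g$ of (\ref{g}) to construct the potentials of Theorem \ref{introgeneric}.

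\subsection{Trigonometric potentials}
Both assertions of Theorem \ref{introbounded} come from summing the inequality of Theorem \ref{main} over the sites.

\begin{proof}[Proof of Theorem \ref{introbounded}]
Let $C$ and $\Sigma$ be given by Theorem \ref{main} for $\lambda=\lambda_j(\kappa)$, and put $C_1=\sum_{\theta\in\Lambda}e^{-|\theta|}$. An eigenfunction $u$ with eigenvalue within $(2+|\lambda|)^{-C}$ of $\lambda$ satisfies
$$\|u\|_2^2\le\|u\|_\infty^2\le\Bigl(\sum_\xi|a(\xi)|\Bigr)^2\le C_1^2C\sum_{\xi\in\Sigma}|a(\xi)|^2\le C_1^2C\|u\|_2^2 .$$
This bounds the sup norm. Now sum the inequality between the first and fourth terms over an orthonormal family of such eigenfunctions. By Bessel's inequality, the family has at most $C_1^2C^2$ members. The theorem follows on enlarging $C$.
\end{proof}

\subsection{Analytic potentials}
Here $\Lambda=\ZZ^2$ and $\kappa=0$. We first produce tight clusters of eigenvalues.

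\begin{lemm}\label{cluster}
Let $V_0$ be a real trigonometric polynomial of mean zero, let $r\ge3$ be an integer, and let $\delta>0$. There are $c>0$, a finite set $S$, and a sequence $R\to\infty$ along which the following holds. For some potential $V$ with frequencies in $S$ and $\|V-V_0\|_\rho<\delta$, and for some $\lambda=R^2+o(1)$, the operator $-\Delta+V$ has at least $r$ eigenvalues within $e^{-cR\log R}$ of $\lambda$.
\end{lemm}

\begin{proof}
Choose $\theta_1,\dots,\theta_r\in\ZZ^2\setminus\{0\}$, parallel neither to one another nor to a frequency of $V_0$. For $s\in(0,\infty)^r$ put $V_s=V_0+2\sum\sqrt{s_j}\cos(\theta_j\cdot x)$, and let $S$ be its set of frequencies. The function (\ref{g}) for $V_s$ is
$$g_s=g_0-\sum_js_jb_j,\qquad b_j(z)=\frac{|\theta_j|^2}{2(z\cdot\theta_j)^2}.$$
Let $z_i$ be a unit vector very close to one orthogonal to $\theta_i$. The $g_0(z_i)$ stay bounded, say by $G-1$ in absolute value. The matrix $(b_j(z_i))$ has bounded entries off the diagonal and arbitrarily large ones on it. So it is invertible, and the system $g_s(z_i)=-G$ has a solution $s^0$ with arbitrarily small positive coordinates. Fix the $z_i$ so that $\|V_{s^0}-V_0\|_\rho<\delta$. We also require that their slopes be irrational, and that their arguments $\beta_i$, together with $\pi$, be linearly independent over $\QQ$.

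Since $r\ne2$, we can define $\alpha_1,\dots,\alpha_r$ by $2\alpha_i-\sum_j\alpha_j=\beta_i$. By Hecke \cite{He20}, every open sector contains infinitely many Gaussian primes. Take Gaussian primes $\varpi_j\to\infty$ with arguments tending to $\alpha_j$, and put
$$R=\prod_j|\varpi_j|,\qquad \xi_i=\varpi_i\prod_{j\ne i}\overline{\varpi}_j .$$
Then $|\xi_i|=R$ and $\xi_i/R\to z_i$. By unique factorization, the arguments of the lattice points on the circle of radius $R$ tend to the numbers $k\pi/2+\sum\pm\alpha_j$ with $0\le k\le3$, which are distinct modulo $2\pi$. So these points are at mutual distances $\gg R$.

Let $B_i$ be the set of lattice points within $c_0R$ of $\xi_i$. For a small fixed $c_0$, the $B_i$ are disjoint, $B_i$ meets the circle only in $\xi_i$, and $|\xi\cdot\theta|\gg R$ for $\xi\in B_i$ and $\theta\in S$. Put $\lambda=R^2+G/R^2$, and let $s$ range over a small closed ball about $s^0$.

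On $B_i\setminus\{\xi_i\}$, let $\mathsf D$ be multiplication by $|\xi|^2-\lambda$, and let $\mathsf V$ be the matrix $(v_{\xi-\xi'})$ of $V_s$. The diagonal entries of $\mathsf D$ are at least $1/2$ in absolute value. Those at two points differing by an element of $S$ differ by $\gg R$. Hence $\|\mathsf D^{-1}\mathsf V\mathsf D^{-1}\|=O(1/R)$, and the Neumann series for $(\mathsf D+\mathsf V)^{-1}$ converges. Its term with $n$ factors $\mathsf D^{-1}$ has norm at most $C^nR^{-\lfloor n/2\rfloor}$, and only connects points at distance $O(n)$.

Let $a_i$ be the function supported on $B_i$ that equals $1$ at $\xi_i$ and satisfies (\ref{eq}), with $\lambda'=\lambda$, on $B_i\setminus\{\xi_i\}$. By the last estimate, $a_i=O(e^{-2cR\log R})$ within any fixed distance of the complement of $B_i$, for some $c>0$. Equation (\ref{eq}) at $\xi_i$ reads $-G/R^2=\Psi_i(s)$, where $\Psi_i$ is the series defining $\Phi_k$, taken over all $n$ and restricted to $\xi_i+\theta_j\in B_i$.

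In this series the terms with $n\ge6$ contribute $O(R^{-3})$. So do those with $3\le n\le5$, because $z_i$ has irrational slope and all their denominators are $\gg R$. The terms with $n\le2$ were computed in Lemma \ref{expansion}. We obtain
$$R^2\Psi_i(s)=g_s(z_i)+O(1/R),$$
uniformly in $s$. The $\Psi_i$ are continuous, and $s\mapsto(g_s(z_i))_i$ is an invertible affine map. By Brouwer's fixed point theorem, for large $R$ there is an $s$ in the ball with $R^2\Psi_i(s)=-G$ for all $i$.

For this $s$, each $a_i$ satisfies (\ref{eq}) except at $O(R)$ points adjacent to $B_i$. The $a_i$ have disjoint supports. So the corresponding functions on $\TT$ span an $r$-dimensional space on which $\|(-\Delta+V_s-\lambda)u\|_2\le e^{-cR\log R}\|u\|_2$. The spectral theorem concludes the proof.
\end{proof}

The reproducing kernel of a cluster has a large sup norm, as in \cite[\S4.4]{TZ02}. We turn it into an approximate eigenfunction by a further small change of the potential.

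\begin{proof}[Proof of Theorem \ref{introgeneric}]
Generic simplicity follows from the argument of Albert \cite{Al75}. The potentials whose first $j$ eigenvalues are simple form an open set. If $u$ and $u'$ are real orthonormal eigenfunctions with the same eigenvalue, then $uu'\ne0$ by analyticity. Any real trigonometric polynomial $W$ with $\int Wuu'\ne0$ splits that eigenvalue to first order. Repeating this shows that the set is dense.

By Baire's theorem, it remains to show for each $r\ge3$ that the interior of $\{V:M(V,0)\ge\sqrt r/2\}$ is dense. Trigonometric polynomials are dense in $\mathcal A_\rho$, and constants do not affect $M$. So it is enough to find an open set of such potentials within $o(1)$ of the potential $V$ of Lemma \ref{cluster}, as $R\to\infty$. We work with real functions and put $H=-\Delta+V$.

By the min-max principle, the number of eigenvalues of $H$ within $1$ of $\lambda$ is at most the number of lattice points with $|\xi|^2=R^2+O(1)$. This is $O(R^{1/2})$ by the divisor bound. By the pigeonhole principle, there is then an $\epsilon$ with
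$$e^{-cR\log R}\le\epsilon\le e^{-(c/2)R\log R}$$
such that no eigenvalue has distance from $\lambda$ in $(\epsilon,\epsilon R^{12}]$. Let $\mathcal E$ be the span of the eigenfunctions with eigenvalue within $\epsilon$ of $\lambda$, and let $\Pi$ be the orthogonal projection onto it. Since $\dim\mathcal E\ge r$, its kernel satisfies $N_0:=\Pi(x_0,x_0)\ge r$ at some point $x_0$. The unit vector $u_0=\Pi(\cdot,x_0)/\sqrt{N_0}$ satisfies $u(x_0)=\sqrt{N_0}\langle u,u_0\rangle$ for all $u\in\mathcal E$.

Let $W$ be any potential within distance $1/R$, in $\mathcal A_\rho$, of
$$\sum_{|\theta|\le6R}e^{i\theta\cdot(x-x_0)} .$$
Then $\|W\|_\infty=O(R^2)$ and $\|\epsilon R^5W\|_\rho=o(1)$. The potentials $V+\epsilon R^5W$ will form our open set.

For an eigenfunction of $H$ in $\mathcal E$, equation (\ref{eq}) gives $|a(\xi)|\ll R^{-2}\max_{\theta\in S}|a(\xi-\theta)|$ when $|\xi|\ge2R$. By iteration, the Fourier coefficients with $|\xi|>3R$ of any unit vector in $\mathcal E$ have absolute sum $O(e^{-R})$. So $\int Wuu'=u(x_0)u'(x_0)+o(1)$ for unit vectors $u,u'\in\mathcal E$. In other words, in operator norm,
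\begin{equation}\label{rankone}
\Pi W\Pi=N_0\langle\cdot,u_0\rangle u_0+o(1).
\end{equation}
In particular $N_0=O(R^2)$.

Put $\mathsf L=(H-\lambda)/(\epsilon R^5)+W$. It has the same eigenfunctions as $H+\epsilon R^5W$. The operator $\Pi\mathsf L\Pi$ also satisfies (\ref{rankone}). With $\Pi^\perp=1-\Pi$, the compression $\mathsf L_\perp$ of $\mathsf L$ to $\mathcal E^\perp$ has an inverse of norm $O(R^{-7})$. Hence
$$u_1=u_0-\mathsf L_\perp^{-1}\Pi^\perp Wu_0$$
satisfies $\|(\mathsf L-N_0)u_1\|_2=o(1)$. So $\mathsf L$ has an eigenvalue $\mu=N_0+o(1)$. Let $u$ be a corresponding unit eigenfunction.

Applying $\Pi^\perp$ to $\mathsf Lu=\mu u$ gives $(\mathsf L_\perp-\mu)\Pi^\perp u=-\Pi^\perp W\Pi u$. Thus $h=\Pi^\perp u$ has $\|h\|_2=O(R^{-5})$. Applying $\Pi$ then gives $\Pi u=\langle u,u_0\rangle u_0+o(1)$ in $L^2$. So $|\langle u,u_0\rangle|\to1$, and
$$|(\Pi u)(x_0)|=(1+o(1))\sqrt{N_0}.$$
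Finally, $\|\Delta h\|_2\le\|\Delta u\|_2+\|\Delta\Pi u\|_2=O(R^2)$. Splitting the Fourier series of $h$ at $|\xi|=R^3$ and using the Cauchy--Schwarz inequality,
$$\|h\|_\infty\ll R^3\|h\|_2+R^{-3}\|\Delta h\|_2=o(1).$$
Therefore $|u(x_0)|\ge\sqrt r/2$ for large $R$, uniformly in $W$.
\end{proof}

\section{Some connections to control theory}

Call $b_1,\dots,b_k\in L^2(\TT)$ a {\bf complete set of sensors} if the only $u_0\in L^2(\TT)$ with $\langle e^{-tH_0}u_0,b_j\rangle=0$ for all $j$ and all $t\in(0,1)$ is $u_0=0$. By duality, this is approximate controllability of the heat equation with $k$ scalar controls. Its link with multiplicities goes back to Fattorini \cite{Fa66}, and gives the following.

\begin{prop}
Let $V$ be a real trigonometric polynomial on the square torus. A finite complete set of sensors exists if and only if $V$ is not constant.
\end{prop}

\begin{proof}
By analyticity in $t$ and uniqueness for Dirichlet series, the condition on $u_0$ says that each of its spectral components is orthogonal to every $b_j$. So the $b_j$ are complete exactly when their projections span every eigenspace. Such $b_1,\dots,b_k$ exist if and only if $m(V,0)\le k$. Now $m(V,0)$ is infinite for constant $V$, and finite otherwise by Theorem \ref{introbounded}.
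\end{proof}

Our arguments leave two questions unanswered.
\begin{itemize}
\item[(A)] How fast can the sup norms grow for a nonconstant analytic potential? Are they bounded by a power of $\log\lambda$?
\item[(B)] Does Theorem \ref{introbounded} hold in dimension $d\ge3$ for every real trigonometric polynomial whose frequencies span $\RR^d$?
\end{itemize}
For (B), the cost and the gain in Remark \ref{margin} become $d/(d+1)$ and $2/(d+1)$. They balance only when $d=2$, so the proof of Proposition \ref{curve} does not carry over.

\begin{thebibliography}{99}

\bibitem{Al75} J. H. Albert, Genericity of simple eigenvalues for elliptic PDE's, \emph{Proc. Amer. Math. Soc.} 48 (1975), 413--418.

\bibitem{BLM} D. Bambusi, B. Langella and R. Montalto, Spectral asymptotics of all the eigenvalues of Schr\"odinger operators on flat tori, arXiv:2007.07865.

\bibitem{BP89} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.

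\bibitem{ERT84} G. Eskin, J. Ralston and E. Trubowitz, On isospectral periodic potentials in $\RR^n$, \emph{Comm. Pure Appl. Math.} 37 (1984), 647--676.

\bibitem{Fa66} H. O. Fattorini, Some remarks on complete controllability, \emph{SIAM J. Control} 4 (1966), 686--694.

\bibitem{FKT90} J. Feldman, H. Kn\"orrer and E. Trubowitz, The perturbatively stable spectrum of a periodic Schr\"odinger operator, \emph{Invent. Math.} 100 (1990), 259--300.

\bibitem{Fr90} L. Friedlander, On the spectrum of the periodic problem for the Schr\"odinger operator, \emph{Comm. Partial Differential Equations} 15 (1990), 1631--1647.

\bibitem{HB09} D. R. Heath-Brown, Sums and differences of three $k$th powers, \emph{J. Number Theory} 129 (2009), 1579--1594.

\bibitem{He20} E. Hecke, Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II, \emph{Math. Z.} 6 (1920), 11--51.

\bibitem{Hu07} M. N. Huxley, The integer points in a plane curve, \emph{Funct. Approx. Comment. Math.} 37 (2007), 213--231.

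\bibitem{MW66} W. Magnus and S. Winkler, \emph{Hill's Equation}, Interscience, New York, 1966.

\bibitem{MO75} V. A. Marchenko and I. V. Ostrovskii, A characterization of the spectrum of the Hill operator, \emph{Mat. Sb.} 97 (1975), 540--606.

\bibitem{TZ02} J. A. Toth and S. Zelditch, Riemannian manifolds with uniformly bounded eigenfunctions, \emph{Duke Math. J.} 111 (2002), 97--132; arXiv:math-ph/0002038.

\bibitem{Wa11} W.-M. Wang, Eigenfunction localization for the 2D periodic Schr\"odinger operator, \emph{Int. Math. Res. Not.} (2011), no. 8, 1804--1838; arXiv:1009.0994.

\end{thebibliography}

\end{document}
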